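\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CD}{\mathcal D}
\newcommand{\ms}{\mathfrak s}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[A closing lemma in dimension six]
{Existence and equidistribution of embedded $J$-holomorphic curves in
Calabi--Yau six-manifolds for generic $J$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $C^\infty$ closing lemma for pseudoholomorphic curves in
dimension six. On a closed symplectic six-manifold $(M,\omega)$ with
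rational symplectic class, every compatible almost complex structure is
a $C^\infty$ limit of compatible structures carrying closed holomorphic
curves, and these curves equidistribute to $\omega^2$. We deduce that a
generic compatible $J$ has an equidistributing sequence of
\emph{embedded} $J$-holomorphic curves if and only if
$c_1\cdot[\omega]^2\ge0$. This covers the Calabi--Yau and monotone cases
and requires no hypothesis on Gromov--Witten invariants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of real
dimension six, and let $\CJ_\omega$ be the space of compatible almost
complex structures with the $C^\infty$ topology. Curves in this paper are
closed and connected. Oh and Zhu \cite{OZ} showed that when
$c_1(M,\omega)=0$ and $J$ is generic, every somewhere injective
$J$-holomorphic curve is embedded and Fredholm regular. These embedded
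curves are the objects behind the BPS counts, and much is now known about
them. They are super-rigid \cite{W}, and the Gopakumar--Vafa invariants
built from them are integers \cite{IP} which vanish in large genus
\cite{DIW}.

None of these results says that a generic $J$ has any curve at all. The
usual source of curves is a non-zero Gromov--Witten invariant, and there
may be none. On the torus $T^6$, for example, the invariants of all
non-zero classes vanish. We show that embedded curves nevertheless exist
and fill the manifold.

Say that a sequence of curves $\Sigma_j$ \emph{equidistributes} if
\[
\frac{\int_{\Sigma_j}\alpha}{\int_{\Sigma_j}\omega}\longrightarrow
\frac{\int_M\alpha\wedge\omega^2}{\int_M\omega^3}
\qquad\text{for every smooth $2$-form $\alpha$.}
\]
The union of such a sequence is dense in $M$.

\begin{thm}\label{thm:generic}
Assume that $[\omega]$ is rational and $c_1(M,\omega)\cdot[\omega]^2\ge0$.
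Then for every $J$ in a residual subset of $\CJ_\omega$ there is an
equidistributing sequence of embedded, Fredholm regular $J$-holomorphic
curves. Their genera tend to infinity, and their classes are Poincar\'e
dual to multiples of $[\omega]^2$.
\end{thm}

The hypothesis on $c_1$ is necessary. If $c_1\cdot[\omega]^2<0$, the
curves in an equidistributing sequence eventually have negative index,
which a generic $J$ does not allow.

Theorem \ref{thm:generic} follows from a closing lemma that needs no
assumption on $c_1$.

\begin{thm}\label{thm:closing}
Assume that $[\omega]$ is rational, and let $J\in\CJ_\omega$. There are
$J_j\in\CJ_\omega$ converging to $J$ in $C^\infty$, and immersed,
somewhere injective $J_j$-holomorphic curves $\Sigma_j$ which
equidistribute. Their genera tend to infinity, and their classes are
Poincar\'e dual to multiples of $[\omega]^2$.
\end{thm}

In the setting of \cite{OZ} we obtain the following.

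\begin{cor}
On a closed symplectic Calabi--Yau six-manifold with rational symplectic
class, a generic compatible $J$ has infinitely many rigid embedded
$J$-holomorphic curves, and their union is dense.
\end{cor}

Theorem \ref{thm:generic} also applies to every monotone six-manifold,
since its symplectic class is rational after scaling. We make no claim
about the non-vanishing of any invariant, nor about every individual $J$.

The closest earlier work is that of Donaldson \cite{D} and Auroux
\cite{A1,A2}. They construct surfaces dual to $k^2[\omega]^2$ whose tangent
planes are within angle $O(k^{-1/2})$ of complex lines and whose
curvature is $O(k^{1/2})$. Such a surface is holomorphic for a structure
which is H\"older close to $J$, but these estimates do not make that
structure even $C^1$ close. Curves which persist on an open set of $J$
while their count vanishes appear, in dimension four, in \cite{J}.
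Theorem \ref{thm:generic} is an analogue of the generic density and
equidistribution theorems for Reeb orbits \cite{I} and minimal
hypersurfaces \cite{MNS}. Those rest on Weyl laws, whereas our proof is a
direct construction.

The difficulty is that we have no useful bound for an inverse of the
Cauchy--Riemann operator on a Donaldson curve. We avoid inverting it, by
means of two observations.

First, three general lines in $\C^3$ are the asymptotes of a twisted
cubic. Hence three sheets passing near a common point can be joined
without imposing any incidence condition. This is where the dimension is
used.

Second, we move each sheet around a small circle, and join the three
circles of sheets by arbitrary rotations or reflections. Up to a
negligible error, only boundedly many Fourier modes of the
Cauchy--Riemann equation matter, while the rotation angles are as
numerous as we like. The problem is then underdetermined. After solving
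it we make the angles rational, which closes up the curve. The remaining
error is smooth along the circles, so the perturbation of $J$ that
absorbs it is small however large the denominators are.

The paper is organized as follows. Section \ref{sec:don} provides a
family of Donaldson curves. Section \ref{sec:tri} describes the twisted
cubics and states an algebraic lemma, which is proved in Section
\ref{sec:lemma}. Section \ref{sec:random} chooses the sheets and the
junctions at random, and Section \ref{sec:glue} glues them. Section
\ref{sec:modes} removes the low Fourier modes of the error. The two
theorems are proved in Section \ref{sec:close}.

Several ingredients have precedents. The twisted cubics are smoothings of
ghost components, as studied in \cite{DW}. Necks exerting forces on
sheets are familiar from minimal surface theory \cite{K,Tr}. Attaching
many curves to overcome a cokernel is the method of \cite{GHS}, and
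closed surfaces are assembled from equidistributed pieces in \cite{KM}.
The sampling argument in Proposition \ref{prop:config}(c) is the one used
to approximate zonoids by zonotopes \cite{Ta}.

\section{Donaldson curves}\label{sec:don}

\subsection{Analytic setting}

Scale $\omega$ so that $[\omega/2\pi]$ is integral. Fix $J$ and a large
integer $P$. The integer $k$ will tend to infinity. Put
$\omega_k=k\omega$, and measure all lengths in the metric
$\omega_k(\cdot,J\cdot)$. We use the parameters
\[
\sigma=k^{-1/2},\quad q=\sigma^{1/12000},\quad m=q^{-20},\quad
s=q^{40},\quad \rho=q^{4000},\quad A=\lfloor q^{-1}\rho^{-4}\rfloor .
\]
Thus $\rho=s^{100}$ and $\sigma=\rho^3$. There will be $A$ sheets, moving
in circles of radius about $q\rho$. On each sheet there will be about $m$
junctions per unit area, of size $\rho$ and at mutual distance at least
$s$. We also use two much larger scales,
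\[
h_1=q^{1/100},\qquad h=h_1^{1/(\kappa+1)},
\]
where $\kappa$ is the absolute constant of Lemma \ref{lem:mix}.

Constants implicit in $\lesssim$ and $O(\cdot)$ are independent of $k$.
They may depend on $(M,\omega,J)$, on $P$, on the number of derivatives
taken, and on the number of steps in a finite iteration. We write
$f=O_h(K)$ if $|\nabla^jf|\lesssim Kh^{-j}$ for all $j$. Fix a cover of
$M$ by unit balls $U$ with bounded overlap, and put
\[
\|\alpha\|_j=\sum_U\|\alpha\|_{C^j(U)},\qquad
\|\alpha\|_*=\|\nabla\alpha\|_2+\sigma\|\alpha\|_0 .
\]
Let $\chi$ be a cut-off function equal to $1$ on $[0,\frac12]$ and to $0$
on $[1,\infty)$.

The \emph{error} of an oriented surface with positive orthonormal frame
$X,Y$ is the complex bivector
\[
X\wedge_\C Y=X\wedge_\C(Y-JX)\in\Lambda^2_\C TM .
\]
It vanishes exactly where the tangent plane is complex. The integral of a
$(2,0)$-form over the surface is the integral of its pairing with the
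error. If the tangent plane is at a small angle from a complex line
$\ell$, the error differs from its projection to
$E_\ell=\ell\wedge_\C TM$ by a relative amount of the order of that
angle. We therefore usually replace the error by this projection.

\subsection{A family of Donaldson curves}

Put $L=10^5$.

\begin{prop}\label{prop:family}
There are balls $B'\subset\R^{N'}$ and $B''\subset\C^{N''}$ centred at
$0$, and a ball $\mathcal V\subset\C^{N''}$, all independent of $k$, and
for large $k$ a family of surfaces $C_\theta\subset M$,
$\theta\in B'\times B''$, with the following properties.
\begin{enumerate}
\item[(a)] $C_\theta$ is connected, embedded and dual to
$[\omega_k/2\pi]^2$. It has a tubular neighbourhood of uniform size, its
geometry and its dependence on $\theta$ are uniformly bounded to all
orders, and its error is $O(\sigma)$ with all derivatives.
\item[(b)] The normal velocity $V_v$ in the direction $v\in\C^{N''}$ is
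holomorphic, and complex linear in $v$, up to $O(\sigma)$. The map from
$v$ to the holomorphic $L$-jet of $V_v$ at any point has a uniformly
bounded right inverse. For $v\in\mathcal V$ we have $|V_v|\gtrsim1$
everywhere.
\item[(c)] Every point of $M$ lies on some $C_{(u,0)}$ with
$u\in\frac12B'$.
\item[(d)] For every $2$-form $\alpha$,
\begin{equation}\label{eq:equi}
\Big|\int_{C_\theta}\alpha-\frac1{4\pi^2}\int_M\omega_k^2\wedge\alpha\Big|
\lesssim\|d\alpha\|_0 .
\end{equation}
If $\alpha$ has type $(2,0)$, then
\begin{equation}\label{eq:charge}
\Big|\int_{C_\theta}\alpha\Big|\lesssim\sigma\|\alpha\|_* .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Take a Hermitian line bundle with curvature $-i\omega_k$. A sequence of
sections is \emph{asymptotically holomorphic} if all their derivatives
are $O(1)$ and all derivatives of their $\bar\partial$ are $O(\sigma)$.
We use three known facts.
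\begin{itemize}
\item Any asymptotically holomorphic tuple of sections has an arbitrarily
$C^1$-small asymptotically holomorphic perturbation which is uniformly
transverse to zero \cite[Theorem 1.1]{A2}.
\item At each point there is an asymptotically holomorphic peak section,
with Gaussian decay and bounded below on the unit ball
\cite[Lemma 2.3]{A2}.
\item The zero set of a uniformly transverse pair is connected for large
$k$ \cite{A1}.
\end{itemize}
Apply the first fact three times, with decreasing perturbations. We get
sections such that $\ms_1$, $(\ms_1,\ms_2)$ and $(\ms_1,\dots,\ms_4)$ are
all uniformly transverse to zero. For dimension reasons the last tuple is
bounded away from zero.

Split a unit net in $M$ into boundedly many widely separated classes. For
each class and each monomial of degree at most $L$, sum the products of
the peak sections with this monomial in local coordinates. Placing these
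sums in either component, we get boundedly many pairs of sections which
uniformly span the holomorphic $L$-jets at every point. Adjoin the pair
$(\ms_3,\ms_4)$. Let $C_{(0,\tau)}$ be the zero set of $(\ms_1,\ms_2)$
plus the combination of these pairs with small coefficients $\tau$, and
let $\mathcal V$ be a small ball about the vector representing
$(\ms_3,\ms_4)$.

Fix functions $H_b$ whose differentials span $T^*M$. Let $C_{(u,\tau)}$
be the image of $C_{(0,\tau)}$ under the time-one flow, with respect to
$\omega$, of the Hamiltonian $\sigma\sum u_bH_b$. This flow lifts to the
line bundle, preserves the connection, and changes $J$ by $O(\sigma)$. So
every $C_\theta$ is again cut out by asymptotically holomorphic sections
with the same transversality. This gives (a) and (b).

For (d), call these sections $\ms_1,\ms_2$ again. Put $Z=\{\ms_1=0\}$
and $\vartheta_j=\operatorname{Im}(\nabla\ms_j/\ms_j)$. By Stokes'
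theorem, the difference in \eqref{eq:equi} is a linear combination of
\[
\int_M\vartheta_1\wedge\omega_k\wedge d\alpha\qquad\text{and}\qquad
\int_Z\vartheta_2\wedge d\alpha .
\]
Since $1/|\ms_1|$ and $1/|\ms_2|$ are uniformly locally integrable on $M$
and $Z$ respectively, \eqref{eq:equi} follows.

Now let $\alpha$ have type $(2,0)$, and put $f=\log|\ms_2|$. Then
$\vartheta_2=i(\bar\partial f-\partial f)+O(\sigma/|\ms_2|)$. The tangent
spaces of $Z$ are complex up to $O(\sigma)$, so comparing types gives
\[
\vartheta_2\wedge d\alpha=i\,df\wedge\big(d\alpha-2(d\alpha)^{1,2}\big)
+O(\sigma|d\alpha|/|\ms_2|)\quad\text{on }Z.
\]
The integral of $df\wedge d\alpha$ is zero. The form $(d\alpha)^{1,2}$ is
a contraction of $\alpha$ with the Nijenhuis tensor, so its exterior
derivative is $O(\sigma|\nabla\alpha|+\sigma^2|\alpha|)$. Integration by
parts bounds the integral over $Z$ by $O(\sigma\|\alpha\|_*)$. The
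integral over $M$ is treated in the same way. This proves
\eqref{eq:charge}.

Finally, apply \eqref{eq:equi} to $\omega_k$ cut off on a ball of large
fixed radius. It shows that $C_{(0,0)}$ meets every such ball. So (c)
holds if $B'$ is large.
\end{proof}

We call the surfaces $C_\theta$ \emph{sheets}. On a sheet, let $\ell$ be
the complex line nearest to the tangent plane, and put $N=\ell^\perp$ and
$E=E_\ell$. Up to $O(\sigma)$, the linearization of the error is a
complex linear Cauchy--Riemann operator
\[
D_0:\Gamma(N)\to\Gamma(E),\qquad
D_0\xi=X\wedge(\nabla_Y\xi-J\nabla_X\xi).
\]
Patch the Cauchy kernels of local holomorphic trivializations by a
partition of unity in the source variable $z'$, and multiply by
$\chi(d(z,z')/h)$. The resulting operator $Q$ satisfies
\begin{equation}\label{eq:QS}
D_0Q=1-S .
\end{equation}
The kernel of $S$ is $O_h(h^{-2})$ and is supported where
$h/2\le d(z,z')\le h$. Up to $O(h^{-1})$ it is a fixed function of
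$d(z,z')/h$, times $h^{-2}$, times parallel transport. Let $S^0$ be the
operator with this last kernel. The operator $Q$ sends $O_{h_1}(1)$ to
$O_{h_1}(h)$.

\section{Tripods}\label{sec:tri}

Let $\ell_1,\ell_2,\ell_3$ be independent lines through $0$ in $\C^3$,
spanned by unit vectors $e_j$. Superscripts denote coordinates in the
basis $e_1,e_2,e_3$. Given \emph{offsets} $p_j\in\C^3/\ell_j$, put
\[
a=p_2^1-p_3^1,\qquad b=p_3^2-p_1^2,\qquad c=p_1^3-p_2^3 .
\]
If $abc\ne0$, the equations
\begin{equation}\label{eq:cubic}
\begin{gathered}
(w^1-p_2^1)(w^2-p_1^2)=-ab,\qquad (w^2-p_3^2)(w^3-p_2^3)=-bc,\\
(w^3-p_1^3)(w^1-p_3^1)=-ca
\end{gathered}
\end{equation}
define a twisted cubic with three ends, asymptotic to the lines
$p_j+\ell_j$. The first end is the graph of
$p_1-(ab\,e_2+ca\,e_3)/w^1+O(|w^1|^{-2})$. We call
\[
F_1=-e_1\wedge(ab\,e_2+ca\,e_3)\in E_{\ell_1}
\]
the \emph{force} on the first line, and define $F_2,F_3$ cyclically.

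A \emph{datum} is a triple $d=(\ell,p,V)$ with $p,V\in\C^3/\ell$ and
$V\ne0$. Put
\[
\varphi(t)=t+t^2+\dots+t^P .
\]
Given three data with independent directions, and \emph{phases}
$\gamma_1,\gamma_2,\gamma_3\in O(2)$ acting on $\C$, put $t_j=\gamma_jt$
and use the offsets $p_j+\varphi(t_j)V_j$. We regard the force $F_j$ as a
polynomial in its own variable $t_j$ and in $\bar t_j$.

For a function $G$ of $t$, let $\widehat G(n)$ be its Fourier
coefficients on the circle $|t|=q$. Its \emph{normalized modes} are
\[
G^{[0]}=q^{-2}\widehat G(0),\qquad
G^{[n]}=q^{-|n|}\widehat G(n)\quad(1\le|n|\le P).
\]
Replace one phase $\gamma_j$ by $e^{i\beta}\gamma_j$, and differentiate
the collection $(F_l^{[n]})_{l,n}$ at $\beta=0$. The result has a limit
as $q\to0$, from which it differs by $O(q^2)$. We call this limit a
\emph{response} of the triple.

A \emph{load} on data $d_1,\dots,d_K$ is a collection of vectors
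$f_i^n\in E_{\ell_i}$, $|n|\le P$. Its \emph{imbalance} is
\begin{equation}\label{eq:imb}
\sum_i\Big(f_i^0,\ f_i^0\wedge p_i-\tfrac12f_i^{-1}\wedge V_i\Big)
\in\Lambda^2\C^3\oplus\Lambda^3\C^3 ,
\end{equation}
and the load is \emph{balanced} if this vanishes. Call
$(d_1,\dots,d_K)$ \emph{complete} if the responses of its triples, for
all phases, span the space of balanced loads over $\R$.

\begin{lem}\label{lem:complete}
Every response is balanced. There is $K_0$ such that for $K\ge K_0$ and
every datum $d_1$, the tuple $(d_1,\dots,d_K)$ lies in the interior of
the set of complete tuples for almost all $(d_2,\dots,d_K)$.
\end{lem}

The proof is postponed to Section \ref{sec:lemma}.

\section{A random configuration}\label{sec:random}

\subsection{The sheets}

Choose $(\theta_i,v_i)$, $1\le i\le A$, independently from a smooth
density which is compactly supported in $B'\times B''\times\mathcal V$
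and positive on the product of the closed concentric balls of half the
radius. Put $C_i=C_{\theta_i}$ and $V_i=V_{v_i}$. ``With high
probability'' means with probability tending to $1$ as $k\to\infty$.

Let $\Gamma$ be a maximal $\sigma$-separated subset of $M$. On $\Gamma$
let $dx$ be the measure given by the volumes of the Voronoi cells, and
let $d'x$ be $dx$ divided by the volume of a ball of radius $\rho$ in
$\R^4$. For $x\in\Gamma$, let $I_x$ be the set of $i$ such that $C_i$
passes within $\rho$ of $x$, and let $z_i(x)$ be the nearest point of
$C_i$. Such a sheet has a datum $d_i(x)=(\ell,p,V)$ in $T_xM$. Here
$\ell$ and $V$ are transported from $z_i(x)$, and
$p=\rho^{-1}\exp_x^{-1}z_i(x)$. The measure $\int\delta_{z_i(x)}d'x$
agrees with the area measure of $C_i$ on discs of radius at least $s$, up
to a relative error $O(\rho^{1/2})$.

By Proposition \ref{prop:family}(b) and (c), the law of $d_i(x)$ on the
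event $i\in I_x$ is
\begin{equation}\label{eq:law}
\rho^4\big(w_x(\ell,V)+O(\rho)\big)\,d\ell\,dV\,dp,\qquad |p|\le1 ,
\end{equation}
where $w_x$ is bounded with all derivatives, including those in $x$, and
has total mass $\gtrsim1$. For bounded $G$, Bernstein's inequality gives
\begin{equation}\label{eq:lln}
q\sum_{i\in I_x}G(d_i(x))=\int G\,w_x\,d\ell\,dV\,dp+O(q^{1/3})
\end{equation}
outside an event of probability $\exp(-q^{-1/4})$. We use \eqref{eq:lln}
only for polynomially many pairs $(x,G)$, and so may assume that it holds
for all of them. In particular $\#I_x\asymp q^{-1}$.

A \emph{load on the sheets} is a collection $f$ of sections $f^n$ of $E$
over the $C_i$, for $|n|\le P$. Define
\[
\pi_i:E_\ell\to\Lambda^2T_xM\oplus\Lambda^3T_xM,\quad
\pi_if=(f,f\wedge p_i),\qquad G_x=q\sum_{i\in I_x}\pi_i\pi_i^* .
\]
By \eqref{eq:lln}, $G_x=\overline G_x+O(q^{1/3})$. Here $\overline G_x$
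is smooth in $x$, it is block diagonal because $p$ has mean zero, and it
is uniformly positive because $w_x$ is bounded.

Let $\sP f(x)$ be $qG_x^{-1}$ times the imbalance of the load
$(f(z_i(x)))_{i\in I_x}$. Regard $\pi_i^*Y$ as a load with only the mode
$n=0$. Then
\begin{equation}\label{eq:bal}
\big(f(z_i(x))-\pi_i^*\sP f(x)\big)_{i\in I_x}\quad\text{is balanced.}
\end{equation}
For a field $Y$ on $\Gamma$, let $\sR Y$ be the measure
$\int\pi_i^*Y(x)\,\delta_{z_i(x)}\,d'x$ on each $C_i$. Put $T=\sP S\sR$.
This operator is bounded in the supremum norm.

\begin{lem}\label{lem:mix}
There are absolute constants $n_0,\kappa$ such that with high probability
\[
\|T^{n_0}Y\|_\infty\lesssim h\|Y\|_\infty+\|T_0Y\|_\infty
\qquad\text{for all }Y.
\]
Here $T_0Y(x)=\int K(x,x')Y(x')\,dx'$, where $K(x,\cdot)$ is supported
within $2h$ of $x$, has $C^3$ norm $\lesssim h^{-\kappa}$, and
annihilates the $\Lambda^3$ component.
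\end{lem}

\begin{proof}
Up to $O(h)$ in the supremum operator norm,
$T=\overline G^{-1}\sum_iX_i$, where $X_i=q\pi_iS^0\sR$ involves only the
$i$-th sheet. The $X_i$ are independent.

By Proposition \ref{prop:family}(b), the displacements of a sheet at two
points at distance $\asymp h$ can be prescribed independently, with a
right inverse of norm $\lesssim h^{-1}$. To compute the kernel of
$\E X_i$ at $(x,x')$, we may therefore use the two offsets
$\rho p,\rho p'$ as part of a coordinate system on the parameter space.
The resulting integrand is smooth in $(x,x',\rho p,\rho p')$, with four
derivatives bounded by a fixed power of $h^{-1}$, apart from the explicit
factors $p$ and $p'$ in $\pi_i$ and $\pi_i^*$. The term containing the
factor $p'$ integrates to zero at leading order. Hence
$\overline G^{-1}\sum\E X_i=T_0+O(\rho^{1/2})$ with $T_0$ as stated.

The row and column sums of the kernel $|X_i|$ are $O(q)$, and those of
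$\sum_i\E|X_i|$ are $O(1)$. By Schur's test, the $L^2(dx)$ norms of
$X_i$, $\sum\E X_iX_i^*$ and $\sum\E X_i^*X_i$ are all $O(q)$. The matrix
Bernstein inequality \cite[Theorem 1.6]{Tp} bounds the probability of
$\|\sum(X_i-\E X_i)\|\ge\lambda$, for $\lambda\le1$, by
$O(\#\Gamma)\exp(-c\lambda^2/q)$. So with high probability
\[
T_1=\overline G^{-1}\sum(X_i-\E X_i)
\]
has $L^2$ norm at most $q^{1/3}$. It is also bounded in the supremum
norm, and it moves supports by at most $2h$. Consequently
\[
\|T_0T_1^jY\|_\infty\lesssim h^{-\kappa}q^{1/3}\|Y\|_\infty\quad(j\ge1),
\qquad
\|T_1^{n_0}Y\|_\infty\lesssim\sigma^{-3}q^{n_0/3}\|Y\|_\infty .
\]
Take $n_0$ large and expand
$(T_0+T_1)^{n_0}=T_1^{n_0}+\sum_{j<n_0}(T_0+T_1)^{n_0-1-j}T_0T_1^j$.
\end{proof}

\subsection{The junctions}

A \emph{tripod} consists of a centre $x\in\Gamma$, three sheets in $I_x$
and three phases, subject to
\begin{equation}\label{eq:nondeg}
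|e_1\wedge e_2\wedge e_3|,\ |a|,\ |b|,\ |c|\ \ge\ \delta .
\end{equation}
The constant $\delta>0$ is chosen in the proof below. The \emph{feet} of
the tripod are the three points $z_i(x)$. Given a finite set of tripods,
put
\[
\mu_t=\frac{2\pi i}{m}\sum_{\text{feet }z}F_z(t)\,\delta_z ,
\]
where $F_z$ is the force at the foot $z$. A vector $\beta$ of angles,
three for each tripod, rotates the phases and changes $\mu_t$ to
$\mu_t(\beta)$. Let $\dot\mu(\beta)$ be $2\pi i/m$ times the sum of the
responses with coefficients $\beta$, placed at the feet.

\begin{prop}\label{prop:config}
Fix a constant $h_0>0$. For large $k$ there are sheets satisfying
\eqref{eq:lln} and the conclusion of Lemma \ref{lem:mix}, and a finite
set of tripods, with the following properties.
\begin{enumerate}
\item[(a)] The feet on each sheet are $10s$-separated, and every disc of
radius $q^4$ contains $O(mq^8)$ of them.
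\item[(b)] Each coefficient $\mu$ of the polynomial $\mu_t$ satisfies
$|\mu(\psi)|\lesssim q^4\|\psi\|_{C^1}$ for test sections $\psi$
supported in a unit disc of a sheet.
\item[(c)] Suppose that for each $x\in\Gamma$ we are given a balanced
load $(f_i(x))_{i\in I_x}$ with $|f_i(x)|\le1$. Then there is $\beta$
with $\|\beta\|_\infty\lesssim1$ such that, on every $C_i$,
\[
S\dot\mu(\beta)=S\int f_i(x)\,\delta_{z_i(x)}\,d'x+O_h(q).
\]
\item[(d)] Each sheet has an $h_0$-separated, $4h_0$-dense set of points,
called \emph{windows}, at distance at least $q^{0.9}\rho$ from the other
sheets, $\rho^{0.9}$ from all centres, and $10s$ from the feet on that
sheet.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: all tripods at one point.} We claim that, for a suitable
$\delta$, every balanced load $f$ on $I_x$ can be written as
\begin{equation}\label{eq:rep}
f=2\pi i\,q^2\sum_{\text{triples}}\int_{O(2)^3}
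\sum_{j=1}^3\beta_j\cdot(\text{$j$-th response})\,d\gamma ,
\end{equation}
where the triples satisfy \eqref{eq:nondeg} and the real functions
$\beta_j$ are $O(\|f\|_\infty)$.

Draw a $K$-tuple uniformly from $I_x^K$, and condition on one entry being
$i$. The mean imbalance of $f$ over the tuple has expected norm
$O(K^{-1/2})\|f\|_\infty$. The mean of $\pi_j\pi_j^*$ over the tuple is
uniformly positive with probability $1-O(1/K)$. In that case we can
balance $f$ on the tuple by subtracting a load $(\pi_j^*Y)$, with $|Y|$
bounded by a constant times the mean imbalance.

Fix $K$ large. By Lemma \ref{lem:complete} and compactness of the set of
possible first data, there is a compact set of complete tuples, all of
whose triples satisfy \eqref{eq:nondeg} for some $\delta$, such that the
complement has arbitrarily small measure in every slice with one entry
fixed. On this compact set, balanced loads are integrals of responses
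with uniformly bounded coefficients. Enlarge the set slightly, and apply
\eqref{eq:lln} to the indicator functions of small cubes. It follows that
our tuple lies in the set with conditional probability as close to $1$ as
we wish.

Average the balanced loads over the good tuples, and multiply by
$\#I_x/K$. We get a load of the form \eqref{eq:rep} within
$\frac12\|f\|_\infty$ of $f$. The difference is again balanced, so a
geometric series proves the claim.

\emph{Step 2: sampling.} Give the set of all tripods the measure
$mq^2\,d'x\times(\text{counting measure})\times d\gamma$. Draw
independent samples from the normalized measure, their number being its
total mass rounded to an integer. On each sheet the expected number of
feet per unit area is $O(m)$. Since $mq^8=q^{-12}$, Bernstein's
inequality gives the counting bound in (a).

Say that two samples \emph{conflict} if they have feet within $10s$ on a
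common sheet. For a given unit disc, the expected number of conflicting
pairs having a member with a foot in the disc is $O(m^2s^2)=O(q^{40})$.
By independence, the probability of $n$ disjoint such pairs is
$O(q^{40n})$. Similarly, the probability of $n$ feet in a given disc of
radius $20s$ is $O((ms^2)^n)$. Take $n$ to be a large constant and delete
all conflicting samples. With high probability this removes only $O(1)$
feet from each unit disc. So (a) holds, and the deletion has no effect on
(b) and (c).

\emph{Step 3: proof of (b).} It is enough to show that, for each disc $U$
of a partition of the sheets into regular cells of diameter about $q^4$,
we have $|\mu(U)|\lesssim q^{12}$ in a unitary frame on $U$. Given the
sheets, Bernstein's inequality shows that $\mu(U)$ is within $q^{13}$ of
its conditional expectation. If $U\subset C_i$, that expectation has the
form $q^2\sum_{j\ne l}H(j,l)$, where $H(j,l)$ depends only on the sheets
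$i,j,l$.

The force on $C_i$ is a quadratic form in the vectors
$p_j+\varphi(t_j)V_j$, and it contains no square of the displacement of
$C_i$ itself. The terms containing no $p$ therefore have mean zero over
the phases. The other terms have mean zero under $p\mapsto e^{i\phi}p$.
By \eqref{eq:law}, this rotation preserves the joint law of the three
offsets up to a relative error $O(\rho^{1/2})$, and it preserves
\eqref{eq:nondeg}. So, for fixed $C_i$, the expectation of $q^2\sum H$ is
$O(\rho^{1/2})$.

A sheet $j$ satisfying \eqref{eq:nondeg} stays near $U$ only in a ball of
radius $O(\rho)$. Hence $\sum_l|H(j,l)|\lesssim\rho^2/q$. The same bound
holds with $j$ and $l$ exchanged, and for the expectations of these sums.
By the decoupling inequality \cite{PM}, tail bounds for $\sum H$ follow,
up to absolute constants, from those in which $j$ and $l$ run over two
independent copies of the sheets. Bernstein's inequality, applied first
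in $j$ and then in $l$, now gives $q^2\sum H=O(\rho^{1/2})$ for all $U$,
with high probability.

\emph{Step 4: proof of (c).} Evaluate sections on a $\sigma$-net of the
sheets, and use the supremum norm. The set
$\mathcal Z=\{S\dot\mu(\beta):\|\beta\|_\infty\le1\}$ has support
function $\eta\mapsto\sum_\nu|\langle y_\nu,\eta\rangle|$, where the
$y_\nu$ are the images of the coordinate vectors. By \eqref{eq:rep}, a
fixed multiple of the expectation of this function dominates
$\langle S\int f_i\delta_{z_i}d'x,\eta\rangle$, for every $f$ as in (c).

Symmetrization and the contraction principle
\cite[Lemma 6.3 and Theorem 4.12]{LT}, applied separately to the three
angles of a tripod, give
\[
\E\sup_{\|\eta\|_{\ell^1}\le1}
\Big|\sum_\nu\big(|\langle y_\nu,\eta\rangle|
-\E|\langle y_\nu,\eta\rangle|\big)\Big|
\lesssim\E\Big\|\sum_\nu\pm y_\nu\Big\|_\infty
\lesssim h^{-2}m^{-1/2}\log k ,
\]
with independent random signs. So the supremum is at most $q^4$ with high
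probability. By the separation theorem, every target in (c) is then
within $O(q^4)$ of a fixed multiple of $\mathcal Z$. Both sides of (c)
are $O_h(1)$, and interpolation gives the estimate for derivatives.

\emph{Step 5: proof of (d).} In a disc of radius $h_0$ on $C_i$, take $L$
points with small fixed spacing. By Proposition \ref{prop:family}(b) and
divided differences, the displacements of a sheet near any $l$ of these
points can be prescribed independently. So another given sheet passes
within $q^{0.9}\rho$ of $l$ of them with probability
$O((q^{0.9}\rho)^{4l})$. Since $A(q^{0.9}\rho)^4\le q^{2.6}$, half of the
points violate the first condition in (d) with probability
$O(q^{1.3L})$.

The expected number of samples that make a given point violate one of the
other two conditions is $O(mA\rho^{5.4}+ms^2)=O(q^3)$, and different
points need different samples. So all $L$ points fail with probability
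$O(q^{1.3L})$. We need consider only $O(A\sigma^{-6})=O(q^{-88001})$
discs. A maximal $h_0$-separated set of good points satisfies (d).
\end{proof}

We fix such a configuration from now on. The constant $h_0$ is specified
in Section \ref{sec:close} and depends only on the geometry of the
sheets. For sections $f$ of $E$ and $\zeta$ of $N$ over the sheets, and
for $(2,0)$-forms $\alpha$, define
\[
c_f(\alpha)=\frac1A\sum_i\re\int_{C_i}\alpha(f),\qquad
\Fl_\zeta(\alpha)=\frac1A\sum_i\re\int_{C_i}\iota_\zeta d\alpha .
\]
Computing the first variation of $\int\alpha$ in two ways gives
\begin{equation}\label{eq:stokes}
|c_{D_0\zeta}(\alpha)-\Fl_\zeta(\alpha)|
\lesssim\sigma\|\zeta\|_{C^1}\|\alpha\|_1 .
\end{equation}

\section{Gluing}\label{sec:glue}

\subsection{The approximate leaves}

An \emph{admissible parameter} is a pair $(\zeta,\beta)$, where
$\|\beta\|_\infty\le1$ and $\zeta=(\zeta^n)_{|n|\le P}$ consists of
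sections of $N$ which are $O_{h_1}(1)$. For $|t|$ at most a small
constant, put
\[
\zeta_t=q^2\zeta^0+\sum_{n=1}^P(t^n\zeta^n+\bar t^{\,n}\zeta^{-n}).
\]
Write the sheet $C_{\theta_i+\rho\varphi(t)v_i}$ as a normal graph over
$C_i$, add $m\rho^2\zeta_t$, and call the resulting surface $C_i(t)$.

For each tripod, with sheets $i_j$ and rotated phases $\gamma_j$, and for
each $t$, we join the three surfaces $C_{i_j}(\gamma_jt)$ as follows. Use
geodesic coordinates at the centre, with the basis $e_1,e_2,e_3$. The
$j$-th surface is the graph of a map $y_j$ over the $j$-th axis, with
$dy_j(0)=O(\rho)$ and
\[
y_j(0)=\rho\big(p_j+\varphi(\gamma_jt)V_j\big)+O(m\rho^2).
\]
Take the cubic \eqref{eq:cubic} with offsets $y_j(0)$. For a large
constant $\Lambda$, its $j$-th end over $|w|\ge\Lambda\rho$ is the graph
of $y_j(0)+\varepsilon_j(w)$, where $\varepsilon_j=O(\rho^2/|w|)$. Use
the compact part of the cubic, and continue its ends by the graphs of
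\[
y_j+\chi(|w|/s)\,\varepsilon_j-\chi(|w|/2\Lambda\rho)\,(y_j-y_j(0)).
\]
By Proposition \ref{prop:config}(a), these operations take place on
disjoint parts of the sheets.

For each value of $|t|>0$ we obtain a flat circle bundle, with structure
group $O(2)$, over a closed surface, together with a map to $M$ which
immerses the leaves. The leaves need not be compact. All operators in
this section have bounded range on the leaves, so this causes no
difficulty.

Let $r$ be a smooth weight, comparable to $\rho$ on the compact parts of
the cubics, to $|w|$ on their ends up to $|w|=s$, and to $s$ elsewhere.
In this section, $f=O(Kr^\lambda)$ means that
$|\nabla^jf|\lesssim Kr^{\lambda-j}$ for all $j$.

\emph{Every estimate in this section, except \eqref{eq:compat}, also
holds for all derivatives in $t$, and for the derivative in the direction
of any admissible parameter.} Indeed, these derivatives move the sheets
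by $O(\rho)$, and they move the rescaled cubics with bounded speed inside
the compact family given by \eqref{eq:nondeg}. Each object that we
construct depends, at a given point, on a bounded number of successive
changes of the variable $t$.

Let $\mathcal F(\xi)$ be the error of the normal graph of $\xi$ over a
leaf, pulled back as a density, transported to the leaf and projected to
$E$. Let $D$ be its linearization at $0$. Where $r\ge\rho^{3/4}$, we
identify the leaves and their bundles with the sheets $C_i$ and theirs.
Let $\chi_0$ be a cut-off function which vanishes for $r\le\rho^{3/4}$
and equals $1$ for $r\ge2\rho^{3/4}$. We split errors as
$f=f^{\rm in}+f^{\rm out}$ by a cut-off at $r\asymp\rho^{1/2}$.

\begin{lem}\label{lem:para}
There is a linear operator $\bQ$ such that, for $f=O(r^{-3/2})$,
\[
\bQ f=O(s^{-1}r^{-1/2}),\qquad
D\bQ f=f-\chi_0Sf^{\rm out}+O(\rho^{1/8}r^{-3/2}).
\]
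The same holds in each of the corresponding weighted H\"older norms, with
$\bQ$ gaining one derivative.
\end{lem}

\begin{proof}
The normal bundle of a twisted cubic in $\mathbb P^3$ is
$\mathcal O(5)^{\oplus2}$ \cite{EV}. A normal field is bounded in the
Euclidean metric if it vanishes at the three points at infinity, and it
decays if it vanishes there twice. Decaying fields thus correspond to the
bundle $\mathcal O(-1)^{\oplus2}$, on which $\bar\partial$ is invertible.
Hence the normal operator of the affine cubic is invertible from fields
of size $r^{-1/2}$ to errors of size $r^{-3/2}$. The bound is scale
invariant, and it is uniform under \eqref{eq:nondeg}.

Solve for $f^{\rm in}$ on the cubic. The $L^1$ norm of $f^{\rm in}$ is
$O(\rho^{1/4})$, so the solution is $O(\rho^{1/4}r^{-1})$ for
$r\gg\rho^{1/2}$. Cutting it off at $r\asymp\rho^{1/4}$ costs
$O(\rho^{1/8}r^{-3/2})$. In this region $D$ differs from the operator of
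the cubic by a relative error $O(\rho^{1/4})$.

Add $\chi_0Qf^{\rm out}$. We have $Qf^{\rm out}=O(r^{-1/2}+s^{-3/2})$,
and $Qf^{\rm out}=O(\rho^{-1/4})$ where $r\asymp\rho^{3/4}$. So the
cut-off $\chi_0$ again costs $O(\rho^{1/8}r^{-3/2})$. On the support of
$\chi_0$, the relative difference between $D$ and $D_0$ is
$O(\rho^2r^{-2}+\rho)=O(\rho^{1/2})$. Now use \eqref{eq:QS}. The
estimates for derivatives follow from the scaled Schauder estimates.
\end{proof}

\subsection{Reduction to an error on the sheets}

\begin{prop}\label{prop:glue}
For each admissible parameter there are a normal field
$\xi=O(\rho^2s^{-2}r^{-1/2})$, and a section $R$ of $E$ over the sheets
depending on $t$, such that
\begin{gather}
\mathcal F(\xi)=m\rho^2\chi_0R+O(\sigma^{P+2}),\label{eq:F}\\
R=D_0\zeta_t+S\mu_t(\beta)+O_h(s^{1/2}).\label{eq:R}
\end{gather}
For a $(2,0)$-form $\alpha$, let $m\rho^2A\,\Phi(\alpha)$ be the integral
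of $\re\alpha$ over the graphs of $\xi$, taken against the invariant
probability measure on the circle $|t|=q$. Then $\Phi(\alpha)=0$ whenever
$\re\alpha$ is closed, and
\begin{gather}
\Phi(\alpha)=q^2\Fl_{\zeta^0-Q\mu(\beta)^{[0]}}(\alpha)
+O(s^{1/2})\|\alpha\|_* ,\label{eq:Phi}\\
|\Phi(\alpha)-q^2c_{R^{[0]}}(\alpha)|\lesssim
\Big(s\sup_{|t|=q}|R|+\sigma^P\Big)\|\alpha\|_1 .\label{eq:compat}
\end{gather}
\end{prop}

\begin{proof}
In flat space the Cauchy--Riemann equation of a graph is linear.
Therefore
\[
\mathcal F(0)=m\rho^2\chi_0D_0\zeta_t+f_{\rm cut}
+O(\rho^{9/4}s^{-1}r^{-3/2}),
\]
where $f_{\rm cut}=O(\rho^2s^{-1}r^{-3/2})$ comes from differentiating
$\chi(|w|/s)$. The remainder contains the error $O(\sigma)$ of the sheets
and of the coordinates, the error $O(\rho)$ where $r\asymp\rho$, the term
$m\rho^2(1-\chi_0)D_0\zeta_t$, and products of small terms.

Since $\int\bar\partial\chi/w=-\pi$ and $D_0=-2i\,e_j\wedge\bar\partial$
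on the $j$-th axis, the integral of $f_{\rm cut}$ around a foot $z$ is
$2\pi i\rho^2F_z(t)+O(s\rho^2)$. Thus, by Proposition
\ref{prop:config}(a),
\[
Sf_{\rm cut}=m\rho^2\big(S\mu_t(\beta)+O_h(s/h)\big).
\]

Start from $\xi_0=0$ and $R_0=D_0\zeta_t$, and define
\[
f_j=\mathcal F(\xi_j)-m\rho^2\chi_0R_j,\qquad
\xi_{j+1}=\xi_j-\bQ f_j,\qquad
R_{j+1}=R_j+\frac{Sf_j^{\rm out}}{m\rho^2}.
\]
Inductively $\xi_j=O(\rho^2s^{-2}r^{-1/2})$, so
$r^{-1}|\xi_j|+|\nabla\xi_j|\lesssim\rho^{1/4}$. By Lemma \ref{lem:para},
$f_j=O(\rho^{2+j/8}s^{-1}r^{-3/2})$. A bounded number of steps gives
\eqref{eq:F}. Apart from $Sf_{\rm cut}$, the contributions to $R-R_0$ are
$O_h(\rho^{1/8}s^{-5/2})=O_h(s^{10})$. This gives \eqref{eq:R}.

The averaged current of integration is closed, and its class is a
multiple of $[\omega]^2$. As $\omega^2\wedge\alpha=0$, it vanishes on
$\re\alpha$ if that form is closed.

To prove \eqref{eq:Phi}, compare this current with the average of the
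sheets $C_{\theta_i+\rho\varphi(t)v_i}$. By \eqref{eq:charge}, these
sheets contribute $O(\sigma/m\rho^2)\|\alpha\|_*$ to $\Phi$. The
difference of the two currents bounds the $3$-chain swept out by the
normal displacements, together with a cone of volume $O(\rho^3)$ at each
tripod. We integrate $d\alpha$ over this chain. On each unit disc, the
displacement differs in $L^1$ from $m\rho^2(\zeta_t-Q\mu_t(\beta))$ by
$O(m\rho^2s^{1/2})$. Indeed, the cut-off poles have $L^1$ norm
$O(m\rho^2s)$; replacing $Qf_{\rm cut}$ by $m\rho^2Q\mu_t(\beta)$ costs
$O(m\rho^2s|\log s|)$; and the other terms of $\xi$ are $O(\rho^2s^9)$ in
$L^1$. This proves \eqref{eq:Phi}.

For \eqref{eq:compat}, compute $\int\alpha$ instead by pairing $\alpha$
with the error \eqref{eq:F}. On the support of $\chi_0$, the graphs are
$O(\rho^{1/4})$-close in $C^1$ to the sheets $C_i$. The set where
$\chi_0\ne1$ has relative area $O(m\rho^{3/2})$.
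\end{proof}

\section{Removal of the low Fourier modes}\label{sec:modes}

The angles $\beta$ produce only balanced loads. The part of the error
which is detected by ambient $(2,0)$-forms has to be removed by $\zeta$.
This is a problem on all of $M$, whose diameter is of order
$\sigma^{-1}$, and the norm $\|\cdot\|_*$ lets us solve it with only a
logarithmic loss.

\begin{lem}\label{lem:linear}
Let $f=O_{h_1}(1)$ be a load on the sheets. Let $\Psi$ be a real linear
functional on $(2,0)$-forms, vanishing when $\re\alpha$ is closed, such
that
\[
|\Psi(\alpha)|\lesssim\|\alpha\|_*,\qquad
|\Psi(\alpha)-c_{f^0}(\alpha)|\lesssim q\|\alpha\|_1 .
\]
Then there are $\zeta=O_{h_1}(\log k)$ and $\beta=O(\log k)$ with
\[
D_0\zeta+S\dot\mu(\beta)=f+O_{h_1}(h^{1/2}),\qquad
|\Fl_{\zeta^0}(\alpha)-\Psi(\alpha)|\lesssim h^{1/2}\|\alpha\|_* .
\]
\end{lem}

\begin{proof}
\emph{Step 1: the functional $\Psi$.} Let $\CD\alpha$ be the part of
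$d\re\alpha$ of type $(2,1)+(1,2)$. The operator $\Delta=\CD^*\CD$ has
the symbol of $\bar\partial^*\bar\partial$ on $(2,0)$-forms, up to a
constant, so it is of Laplace type.

If $\CD\alpha=0$, then $d\re\alpha=\re\Omega$ for a $(3,0)$-form
$\Omega$. The $(3,1)$ part of $d\re\Omega=0$ gives $\bar\partial\Omega=0$,
so $d\Omega$ has type $(2,2)$. Hence
\[
\int\re\Omega\wedge\operatorname{Im}\Omega
=-\int\re\alpha\wedge d\operatorname{Im}\Omega=0 ,
\]
and $\Omega=0$. Thus $\Psi$ vanishes on $\ker\Delta$. Regard $\Psi$ as a
distribution, and put
\[
B=\int_{h_1^2}^\infty\CD e^{-\tau\Delta}\Psi\,d\tau ,\qquad\text{so that}
\qquad\langle B,\CD\alpha\rangle=\Psi(e^{-h_1^2\Delta}\alpha).
\]

We use the standard heat kernel estimates on the fixed manifold $M$,
after rescaling. For $\tau\le k$, the $j$-th derivatives of the kernel
are $O(\tau^{-3-j/2}e^{-cd^2/\tau})$. For $\tau\ge k$ they are
$O(\sigma^{6+j}e^{-c\tau/k})$, after the projection to $\ker\Delta$ is
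subtracted.

For $1\le\tau\le k$, the bound $|\Psi|\lesssim\|\cdot\|_*$ shows that the
integrand and its derivatives are $O(\tau^{-1}+\sigma\tau^{-1/2})$. The
range $\tau\ge k$ contributes $O(1)$. For $\tau\le1$ we replace $\Psi$ by
$c_{f^0}$, which is allowed since $q=h_1^{100}$. Because
$\#I_x\lesssim q^{-1}$, the mass of $c_{f^0}$ on a ball of radius at
least $h_1$ is bounded by a constant times the volume. So in this range
the $j$-th derivatives of the integrand are $O(\tau^{-(1+j)/2})$.
Altogether, $B$ and $\nabla B$ are $O_{h_1}(\log k)$.

For a complex line $\ell$ with unit vector $e$, put
$\jmath_\ell\xi=\xi\wedge e\wedge Je$, a real trivector of type
$(2,1)+(1,2)$. As $\ell$ ranges over any set of positive measure, these
trivectors span that space. Since $w_x$ is bounded,
\[
H_x=\int\jmath_\ell\,\jmath_\ell^*\,w_x\,d\ell\,dV\,dp
\]
is uniformly positive. On each sheet let $\zeta'$ be the constant
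multiple of $\jmath_\ell^*H^{-1}B$ for which \eqref{eq:lln} gives
\[
\Fl_{\zeta'}(\alpha)=\langle B,\CD\alpha\rangle+O(q^{1/4})\|\alpha\|_* .
\]
We also have $|\Psi|\lesssim\|\cdot\|_1$ and
$\|\alpha-e^{-h_1^2\Delta}\alpha\|_1\lesssim h_1^2\|\Delta\alpha\|_1
\lesssim h_1^2\|\alpha\|_*$. Therefore
\[
|\Fl_{\zeta'}(\alpha)-\Psi(\alpha)|\lesssim h_1\|\alpha\|_* .
\]
Subtract $D_0\zeta'$ from the mode $0$ of $f$, and call the resulting
load $g_0$. Then $g_0=O_{h_1}(\log k)$, and by \eqref{eq:stokes}
\begin{equation}\label{eq:weak}
|c_{g_0^0}(\alpha)|\lesssim h_1\|\alpha\|_3 .
\end{equation}

\emph{Step 2: the remaining load.} Define $g_{j+1}=S\sR\sP g_j$. By
\eqref{eq:bal} and Proposition \ref{prop:config}(c), there is
$\beta_j=O(\log k)$ with
\[
Sg_j=S\dot\mu(\beta_j)+g_{j+1}+O_h(q^{1/2}).
\]
With \eqref{eq:QS} this gives
\[
g_0=D_0\sum_{j\le n_0}Qg_j+S\dot\mu\Big(\sum_{j\le n_0}\beta_j\Big)
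+S\sR T^{n_0}\sP g_0+O_h(q^{1/2}).
\]
Since $G_x=\overline G_x+O(q^{1/3})$ with $\overline G_x$ block diagonal,
each real component of $T_0\sP g_0(x)$ equals $c_{g_0^0}(\alpha)+O(h)$
for a form with $\|\alpha\|_3\lesssim h^{-\kappa}$. By \eqref{eq:weak}
and $h_1=h^{\kappa+1}$, we get $T_0\sP g_0=O(h)$. Lemma \ref{lem:mix} now
shows that $S\sR T^{n_0}\sP g_0=O_h(h\log k)$.

Take $\zeta=\zeta'+\sum Qg_j$ and $\beta=\sum\beta_j$. The terms $Qg_j$
are $O_{h_1}(h\log k)$, so they change $\Fl$ only by
$O(h\log k)\|\alpha\|_*$.
\end{proof}

\begin{prop}\label{prop:small}
There is an admissible parameter for which all phases lie in a finite
subgroup of $O(2)$ and $R=O_{h_1}(q^P)$ on $|t|=q$, together with all its
derivatives in $\arg t$.
\end{prop}

\begin{proof}
By \eqref{eq:R}, $R-D_0\zeta_t$ is $O_h(1)$ with all derivatives in $t$.
By Taylor's theorem, the part of $R$ on $|t|=q$ with frequencies $|n|>P$
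is therefore $O_h(q^{P+1})$, with all angular derivatives. It remains to
treat the modes $|n|\le P$.

Say that a parameter has \emph{defect $\vartheta$} if
\[
R^{[n]}=O_{h_1}(\vartheta)\quad(|n|\le P),\qquad
|q^{-2}\Phi(\alpha)|\lesssim\vartheta\|\alpha\|_* .
\]
By \eqref{eq:R}, \eqref{eq:Phi} and Proposition \ref{prop:config}(b), the
parameter $0$ has defect $q$.

Suppose that a parameter of size $O(q\log k)$ has defect $\vartheta$,
with $q^P<\vartheta\le q$. Then $\sup_{|t|=q}|R|\lesssim\vartheta$. By
\eqref{eq:compat}, Lemma \ref{lem:linear} applies to
$f^n=R^{[n]}/\vartheta$ and $\Psi=q^{-2}\Phi/\vartheta$. Let
$(\zeta,\beta)$ be its output, and subtract $\vartheta(\zeta,\beta)$ from
the parameter.

Differentiate \eqref{eq:R} and \eqref{eq:Phi} in the direction
$(\zeta,\beta)$. The phases have moved by $O(q\log k)$, and the responses
are accurate to $O(q^2)$. So the derivative of $(R^{[n]})$ is
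\[
D_0\zeta+S\dot\mu(\beta)+O_h(q^{1/2}).
\]
The derivative of $q^{-2}\Phi$ is
$\Fl_{\zeta^0}+O(h\log k)\|\cdot\|_*$, because $Q$ has norm $O(h)$ from
measures to $L^1$. The new parameter therefore has defect
$h^{1/3}\vartheta$, and its size is still $O(q\log k)$.

Since $h$ is a fixed power of $q$, a number of steps independent of $k$
reaches defect $q^P$. Finally, $R$ depends smoothly on $\beta$. An
arbitrarily small further change of $\beta$ makes the angle of every
phase a rational multiple of $\pi$.
\end{proof}

\section{Proof of Lemma \ref{lem:complete}}\label{sec:lemma}

Identify $\Lambda^3\C^3$ with $\C$. A real functional on loads has the
form $\re\sum f_i^n\wedge\eta_{i,n}$, with $\eta_{i,n}\in\C^3/\ell_i$.
Call $\eta$ a \emph{solution} if it annihilates all responses. By
\eqref{eq:imb}, the functionals annihilating the balanced loads are those
with
\[
\eta_{i,0}=v+\lambda p_i,\qquad \eta_{i,-1}=-\tfrac12\lambda V_i
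\qquad(v\in\C^3,\ \lambda\in\C)
\]
and all other modes zero. We call these \emph{standard}.

\emph{Step 1: the equations.} Fix a triple, and let
$W(\cdot,\cdot,\cdot)$ be the third derivative of the cubic form
$-(e_1\wedge e_2\wedge e_3)\,abc$ on $\bigoplus\C^3/\ell_j$. From the
formula for the forces,
\[
\sum_j F_j\wedge\eta_j=\tfrac12W(p,p,\eta).
\]
For $X$ in the first summand and $Y$ in the second, we have, up to a
non-zero factor depending only on the directions,
\begin{equation}\label{eq:W}
W(p,X,Y)=aX^2Y^3+bX^3Y^1-cX^2Y^1 .
\end{equation}
As $p_3$ varies, $(a,b)$ ranges over $\C^2$ and $c$ stays fixed.

Write $\gamma_jt=e^{i\beta_j}t$ or $e^{i\beta_j}\bar t$. In the limit
$q\to0$, only the monomials $t_j^n$, $\bar t_j^{\,n}$ and $t_j\bar t_j$
of $F_j$ contribute to the responses. Pairing their coefficients with
$\eta$ gives a real trigonometric polynomial in
$\beta_1,\beta_2,\beta_3$, and $\eta$ is a solution exactly when all
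these polynomials are constant.

If all three phases are rotations, the coefficient of
$e^{in(\beta_2-\beta_1)}$, $n\ge1$, gives
\begin{equation}\label{eq:A}
W(p,\eta_{1,n},V_2)+\overline{W(p,V_1,\eta_{2,n})}=*.
\end{equation}
Here $*$ denotes terms which depend on the third datum only through
$\ell_3$. If only $\gamma_1$ is a reflection, the coefficient of
$e^{in(\beta_1+\beta_2)}$ gives
\begin{align}
W(p,\eta_{1,-n},V_2)+W(p,V_1,\eta_{2,-n})&=*\qquad(n\ge2),\label{eq:B}\\
W(p,\eta_{1,-1},V_2)+W(p,V_1,\eta_{2,-1})+W(\eta_0,V_1,V_2)&=0,
\label{eq:C}
\end{align}
where $\eta_0=(\eta_{1,0},\eta_{2,0},\eta_{3,0})$. The modes $0$ and $-1$
enter only through equation \eqref{eq:C}, for pairs of oppositely
oriented phases. So standard functionals are solutions, which means that
responses are balanced.

\emph{Step 2: a solution on the set of all data is standard.} Take the
part of \eqref{eq:A} that is complex linear in $b$. It gives
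$\eta_{1,n}^3V_2^1=0$. By varying $\ell_2$, the third coordinate can be
made any covector on $\C^3/\ell_1$, up to scale. So $\eta_{1,n}=0$ for
$n\ge1$.

Equation \eqref{eq:B} gives $\eta_{1,-n}^3V_2^1+V_1^3\eta_{2,-n}^1=0$.
Choosing $\ell_2$ so that $V_1^3=0$, we find that
$\eta_{i,-n}=\lambda_iV_i$ for scalars $\lambda_i$. Then
$\lambda_1+\lambda_2=0$ for general pairs. Applying this to the three
pairs in a general triple containing $d_1$ gives $\lambda_1=0$.

In \eqref{eq:C}, choose $d_2$ so that $V_1^3=V_2^3=0$. By \eqref{eq:W}
the last term then does not involve $\eta_{3,0}$, and the coefficient of
$b$ gives $\eta_{1,-1}^3=0$. So again $\eta_{i,-1}=\lambda_iV_i$, and
\eqref{eq:C} becomes
\begin{equation}\label{eq:C'}
W\big(\eta_0+(\lambda_1+\lambda_2)p,\,V_1,V_2\big)=0 .
\end{equation}
The third datum enters \eqref{eq:C'} through
$\psi(\eta_{3,0}+(\lambda_1+\lambda_2)p_3)$, where
\[
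\psi(X)=V_1^3V_2^1X^2-V_1^2V_2^3X^1 .
\]
For fixed $\ell_3$ this expression is thus independent of $p_3$ and
$V_3$. Every covector $\psi$ on $\C^3/\ell_3$ occurs. Hence $\eta_{3,0}$
is an affine function of $p_3$, independent of $V_3$, and every covector
is an eigenvector of its linear part. That linear part is therefore a
scalar $\lambda(\ell_3)$, and $\lambda_1+\lambda_2=-\lambda(\ell_3)$
whenever $\psi\ne0$. It follows that $\lambda$ is constant and
$\lambda_i=-\lambda/2$.

Subtract the corresponding standard solution. Now $\eta_{i,0}$ depends
only on $\ell_i$. Equation \eqref{eq:C'} with $V_1^3=V_2^3=0$ says that
$\eta_{1,0}$ and $\eta_{2,0}$ agree modulo $\ell_1+\ell_2$. The values on
three independent axes therefore come from a single vector $v$. After
subtracting $v$, the value on any line $\ell$ lies in each of the planes
spanned by $\ell$ and another axis, and so is zero modulo $\ell$.

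\emph{Step 3: finite sets.} Say that a finite set $\mathcal T$ of data
\emph{determines} $d_1$ if every solution on $\mathcal T\cup\{d_1\}$ that
vanishes on $\mathcal T$ also vanishes at $d_1$. Every datum is
determined by some finite set. Indeed, when $\eta_2=\eta_3=0$, two values
of $p_3$ and two directions $\ell_2$ in \eqref{eq:A}--\eqref{eq:C} give
$\eta_{1,n}=0$ for $n\ne0$. Equation \eqref{eq:C} for the pair $(2,3)$
then reads $W(\eta_{1,0},V_2,V_3)=0$, and two choices of $(V_2,V_3)$ give
$\eta_{1,0}=0$.

After clearing denominators, determination and completeness are real
Zariski open conditions. By the Noetherian property, a single finite set
$\mathcal T_0$ determines every datum. By Step 2, every finitely
supported balanced load is a finite combination of responses. So there is
a finite $\mathcal T\supset\mathcal T_0$ whose responses span all
balanced loads on $\mathcal T_0$. A solution on $\mathcal T$ is standard
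on $\mathcal T_0$, and hence on $\mathcal T$. Thus $\mathcal T$ is
complete.

The space of data is connected and real analytic. So, for a given $d_1$,
almost every tuple of length $\#\mathcal T$ is complete, determines
$d_1$, and determines almost every further datum. The lemma follows with
$K_0=\#\mathcal T+1$. \qed

\section{Closing up and generic existence}\label{sec:close}

Take the parameter of Proposition \ref{prop:small}, restrict to $|t|=q$,
and replace the leaves by the graphs of $\xi$. All leaves are now
compact, and their error is $O(q^P)$. We first move this error into the
windows. In the next lemma, lower the weight $r$ near each window so that
it is comparable to $\min(s,q\rho+\text{distance to the window})$.

\begin{lem}\label{lem:window}
There is an absolute constant $\kappa'$ such that, for large $P$, a
further normal perturbation of size $O(q^P\sigma^{-\kappa'})$ makes the
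leaves exactly $J$-holomorphic outside the discs of radius $q\rho$ about
the windows. The estimate includes all scaled derivatives along the
leaves and all derivatives in $\arg t$.
\end{lem}

\begin{proof}
Let $Q_1,S_1$ be the operators of \eqref{eq:QS}, with $h$ replaced by a
small constant. For a bounded section $f$ of $E$, let $\Pi_0f$ be
obtained by integrating $f$ over the Voronoi cell of each window and
concentrating the result in a bump of radius $q\rho$ at that window. Then
\[
f-\Pi_0f=D_0Q_1(f-\Pi_0f)+S_1(f-\Pi_0f),\qquad
\|S_1(f-\Pi_0f)\|_\infty\le Ch_0\|f\|_\infty ,
\]
where $C$ depends only on the geometry of the sheets. We fix $h_0$ so
that $Ch_0\le\frac12$. For $f=O_h(1)$, a Neumann series then solves
\[
D_0\xi'=f-\Pi f ,
\]
with $\Pi f$ a combination of the bumps. The solution is $O(r^{-1})$ near
the windows and $O(s^{-1})$ elsewhere.

The proof of Lemma \ref{lem:para} applies to the lowered weight. It also
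applies to the linearization $D$ at the present leaves, which differs
from the former one by a relative error $O(\rho^{1/4})$. Near the
windows, $D$ differs from $D_0$ by a relative error $O(\rho)$. Given
$g=O(r^{-3/2})$, take $f=Sg^{\rm out}=O_h(s^{-3/2})$. Then
\[
D(\bQ g+\chi_0\xi')+\Pi f=g+O(\rho^{1/8}r^{-3/2}).
\]
Near a window the new error is $O(\rho s^{-3/2}r^{-2})$, which is
acceptable because $r\gtrsim q\rho$.

A second Neumann series shows that $D$, extended by the bumps, has a
right inverse in the weighted H\"older spaces. Its norm and the quadratic
bound for $\mathcal F$ are at most a fixed power of $\sigma^{-1}$, with
exponent independent of $P$. For large $P$, the contraction principle
gives the perturbation on each leaf. The fixed point is unique, so it is
well defined on the circle bundle. Differentiating the fixed point
equation in $\arg t$ gives the remaining estimates.
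\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closing}]
Consider a window $z$ on $C_i$. Over the disc of radius $3q\rho$ about
$z$, the leaf with parameter $t$ is the graph of $\rho\varphi(t)V_i$ plus
a section which is $o(q\rho)$ with its scaled and angular derivatives.
Recall that $\varphi(t)=t+O(q^2)$ and $|V_i|\gtrsim1$. So, after
dilation by $(q\rho)^{-1}$, the union of these graphs is smoothly close
to the product of a disc with a round circle of radius $\asymp1$. It is
therefore an embedded solid torus, with a tubular neighbourhood of radius
$\gtrsim q\rho$.

By Proposition \ref{prop:config}(d), the parts of the leaves that come
from the other sheets, or from the compact parts of the cubics, are at
distance $\gtrsim q^{0.9}\rho$ from $z$. Here we use that the leaves lie
within $O(q\rho)$ of the sheets outside the balls of radius
$\frac12\rho^{0.9}$ about the centres.

Each tangent plane $\Pi$ of a leaf is symplectic. Let $J_\Pi$ be the
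compatible complex structure which preserves $\Pi$ and its symplectic
complement, and which is obtained on each of them from the metric by
polar decomposition. It depends smoothly on $\Pi$, and it equals $J$ when
$\Pi$ is complex. Along the solid torus, write $J_\Pi=J\exp Y$, with $Y$
symmetric and $J$-antilinear. Then $Y$ vanishes outside the disc of
radius $q\rho$. Extend $Y$ to the tubular neighbourhood by a cut-off, and
do the same at every window.

We obtain $J'\in\CJ_\omega$ for which all the leaves are holomorphic. By
Lemma \ref{lem:window}, in the original unscaled metric,
\[
\|J'-J\|_{C^l}\lesssim q^P\sigma^{-\kappa_l},
\]
with $\kappa_l$ independent of $P$. Given $l$, choose
$P>12000\,\kappa_l$ and let $k\to\infty$. Then $J'\to J$ in $C^l$.

Let $\Sigma$ be a leaf. It is closed, connected and immersed, and it is
injective in the windows. It is made from some number $N$ of sheets, so
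its class is dual to $N[\omega_k/2\pi]^2$. Its genus is at least that of
a sheet, which tends to infinity by the adjunction formula. It differs
from the sum of its sheets by the boundary of a $3$-chain of rescaled
volume $O(Nk^3)$. With \eqref{eq:equi} this gives, for each fixed
$2$-form $\alpha$,
\[
\frac{\int_\Sigma\alpha}{\int_\Sigma\omega}
=\frac{\int_M\alpha\wedge\omega^2}{\int_M\omega^3}
+O(\sigma\|\alpha\|_{C^1}),
\]
where the $C^1$ norm is unscaled. A diagonal sequence in $l$ and $k$
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Choose a $C^0$-dense sequence of smooth $2$-forms $\alpha_1,\alpha_2,\dots$.
Let $\mathcal U_j$ be the set of $J\in\CJ_\omega$ admitting an immersed,
somewhere injective, Fredholm regular curve such that
\begin{itemize}
\item its genus is at least $j$ and its class is dual to a multiple of
$[\omega]^2$;
\item for $\alpha_1,\dots,\alpha_j$, the two ratios in the definition of
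equidistribution differ by less than $1/j$.
\end{itemize}
By the implicit function theorem, $\mathcal U_j$ is open. We show that it
is dense.

Theorem \ref{thm:closing} provides, arbitrarily near any $J$, a structure
$J'$ and a curve $u$ with all these properties except perhaps regularity.
Regularity of an immersed curve means that its normal operator $D^N$ is
onto. This operator has index $2c_1([u])\ge0$.

Perturb $J'$ to $J'\exp Y$, where $Y$ vanishes along the curve and is
supported near a small embedded disc of injective points. The curve
remains holomorphic. The operator $D^N$ changes by a zeroth order term
$a$, given by the tangent-to-normal block of the normal derivative of
$Y$. Compatibility does not constrain this block, so $a$ can be any real
linear bundle map supported in the disc.

If $D^N$ has a non-zero cokernel element $\eta$, it also has a non-zero
kernel element $\xi$, since its index is non-negative. By unique
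continuation both are non-zero at some point of the disc. So we can
choose $a$ with $\int\langle\eta,a\xi\rangle\ne0$, and a small multiple
of $a$ lowers the dimension of the cokernel. Finitely many such steps
make $u$ regular. Hence $\mathcal U_j$ is dense.

By \cite[Sections 2 and 4]{OZ}, for $J$ in a residual set, the somewhere
injective curves of index $d$ in a six-manifold with a marked critical
point form a space of dimension $d-4$. Those with a marked double point
form a space of dimension $d-2$. For such $J$ the embedded curves are
dense in each moduli space of regular somewhere injective curves. The
intersection of this residual set with $\bigcap_j\mathcal U_j$ has the
required property.
\end{proof}

\end{document}
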